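\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmmain}{Theorem~\ref{thm:Main}}
\newtheorem*{cormain}{Corollary~\ref{cor:Free}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\tY}{\tilde{Y}}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Surface subgroups and duality groups]{Surface subgroups and Kleinian Poincar\'e duality groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a finitely presented, residually finite, $3$--dimensional Poincar\'e duality group without $\Z^2$ subgroups is the fundamental group of a closed hyperbolic $3$--manifold as soon as it contains one closed surface group. These properties characterize the groups of closed hyperbolic $3$--manifolds. No form of negative curvature is assumed, and the surface need not be embedded or separable.
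\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Which abstract groups are Kleinian? Hruska--Walsh \cite{HW} study this question for relatively hyperbolic groups with planar boundary, and show under natural hypotheses that the parabolic subgroups are virtually surface groups. Behind their question stands Wall's conjecture that every finitely presented $3$--dimensional Poincar\'e duality group, or \emph{$PD_3$ group}, is the fundamental group of a closed aspherical $3$--manifold (see \cite{Wall04}). It implies both the Cannon Conjecture and its relative version \cite{TW}.

A recent preprint proves the Cannon Conjecture \cite{OAI}, and with it Wall's conjecture for word hyperbolic groups. The toral relative version follows by \cite{GMS}. The main remaining difficulty is that a $PD_3$ group comes with no geometry. One is given neither a hyperbolic space nor a boundary at infinity, planar or otherwise. In this article we produce both from algebraic hypotheses.

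\begin{thmmain}
Let $G$ be a finitely presented, residually finite $PD_3$ group with no subgroup isomorphic to $\Z^2$. If $G$ contains the fundamental group of a closed aspherical surface, then $G$ is the fundamental group of a closed hyperbolic $3$--manifold.
\end{thmmain}

Every hypothesis holds for the group of a closed hyperbolic $3$--manifold: residual finiteness by Mal'cev's theorem, and the existence of a surface subgroup by Kahn--Markovic \cite{KM}. Thus the theorem is an algebraic characterization of these groups. It also severely restricts a possible counterexample to Wall's conjecture.

\begin{cormain}
Let $G$ be a finitely presented, residually finite $PD_3$ group without $\Z^2$ subgroups. Either $G$ is the fundamental group of a closed hyperbolic $3$--manifold, or every infinite index subgroup of type $FP_2$ is free.
\end{cormain}

The closest earlier results are of two kinds. Markovic \cite{Mar} recognizes a Kleinian group from its surface subgroups, but he assumes that the group is word hyperbolic and that quasiconvex surfaces separate every pair of boundary points. Without hyperbolicity, Wall's conjecture is known when a normal subgroup yields a fibration or a Seifert fibration \cite{Bow04,Hil}. Heim--Thomas \cite{HT} obtain a coarse version of the fibration theorem. Kapovich--Kleiner \cite{KK} propose a Haken hierarchy for $PD_3$ groups, and point out that transversality and the Loop Theorem are missing. We use neither a hierarchy nor the Cannon Conjecture. We do use geometrization, at the last step. We do not know how to remove residual finiteness or the surface subgroup, and we do not treat groups containing $\Z^2$.

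The proof drills a handlebody out of a finite cover, along a subsurface of the given surface. The complement is a Poincar\'e pair whose boundary has genus at least two. The Dirichlet principle places the lifts of this boundary in the Riemann sphere, and a Kleinian subgroup appears. A convergence action then shows that this subgroup is cut off from the rest of the group by parabolic subgroups, which turn out to be tori. Finally we fill the handlebody back in.

Several steps adapt familiar ideas. Drilling in a finite cover is inspired by Groves--Ha\"{\i}ssinsky--Manning--Osajda--Sisto--Walsh \cite{Drill}, who drill geodesics from hyperbolic groups. The analysis extends the Hilbert--Koebe--Courant uniformization of planar surfaces \cite{Cou}. Our compactification resembles the Floyd boundary (see \cite{Kar}), and our rigid subgroups come from Peterson--Thom \cite{PT}. Thin sets play the role of cut points in Bowditch's work \cite{Bow99}, and are studied using Dunwoody's tracks \cite{Dun85}. Rescaling at an extreme point goes back to Bestvina--Mess \cite{BM}.

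Section~\ref{sec:Prelim} contains background, and Section~\ref{sec:Drill} carries out the drilling. In Section~\ref{sec:Unif} we construct the Kleinian subgroup, and in Section~\ref{sec:Conv} the convergence action. Section~\ref{sec:Thin} produces a splitting over parabolic subgroups, whose vertex group is shown to be Kleinian in Section~\ref{sec:Vertex}. In Section~\ref{sec:Fill} we prove Theorem~\ref{thm:Main} and Corollary~\ref{cor:Free}.

\section{Preliminaries}
\label{sec:Prelim}

Homology has real coefficients unless others are specified.

\begin{defn}[Poincar\'e pairs]
Let $Y$ be a finite connected complex containing a closed connected oriented surface $S$ of genus $g\ge2$. Let $\pi_1Y\to\Gamma$ be an epimorphism, with associated cover $\tY$. Write $\Omega$ for the preimage of $S$ and $P$ for the image of $\pi_1S$. The pair $(Y,S)$ is \emph{Poincar\'e over $\Gamma$} if $H_1(\tY)=0$ and there is a class in $H_3(Y,S)$ with boundary $[S]$ whose cap product gives isomorphisms
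\[
 H^k(Y,S;A)\longrightarrow H_{3-k}(Y;A),\qquad k=1,2,3,
\]
for every $\R\Gamma$--module $A$. It is \emph{irreducible} if $H^1_c(\tY,\Omega)=0$.
\end{defn}

After a homotopy equivalence, $Y$ has a single vertex, which lies in $S$, and all its $2$--cells are triangles. Then $\Gamma$ is the vertex set of $\tY$. The components of $\Omega$ are \emph{sheets}. The sheet $\Omega_0$ through $1$ has vertex set $P$. A cochain is \emph{relative} if it vanishes on $\Omega$, so the only relative $0$--cochain is zero. A \emph{sheet function} is a function on $\Gamma$ that is constant on each coset $xP$. The relative $1$--cocycles are exactly the coboundaries of sheet functions.

\begin{lem}
\label{lem:Duality}
Let $(Y,S)$ be an irreducible Poincar\'e pair over $\Gamma$.
\begin{enumerate}
\item\label{item:Ends} $H_2(\tY)=0$, and a sheet function whose coboundary has finite support is constant.
\item\label{item:Cap} If $\eta$ is a relative $1$--cochain and $\delta\eta$ has finite support, then there is a unique finitely supported relative cochain $\beta$ with $\delta\beta=\delta\eta$.
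\item\label{item:H2} For $H\le\Gamma$, the space of $H$--invariant relative $1$--cocycles supported on finitely many $H$--orbits is isomorphic to $H_2(H)$. Summing over cosets corresponds to the map induced by inclusion, and $\delta1_P$ corresponds to the image of $\pm[S]$.
\item\label{item:D} There is an equivariant linear map $D$, taking $k$--chains to finitely supported relative $(3-k)$--cochains for $k=1,2$, with $\delta D=D\partial$ and $D[\Omega_0]=\pm\delta1_P$.
\end{enumerate}
\end{lem}

\begin{proof}
Duality with $A=\R\Gamma$ gives (\ref{item:Ends}) and (\ref{item:Cap}). Duality with $A=\R[\Gamma/H]$ gives (\ref{item:H2}), since $H_2(\tY/H)=H_2(H)$. For (\ref{item:D}), the sequence $0\to C^1_c\to C^2_c\to Z^3_c\to\R\to0$ of relative cochains is exact. The comparison theorem gives a chain map $D$ into it, whose composition with the cap product is homotopic to the identity in degrees at most $2$. Now apply (\ref{item:H2}) with $H=P$.
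\end{proof}

\begin{defn}[Rigid subgroups]
A function $f$ on $\Gamma$ is \emph{Dirichlet} if $\delta f\in\ell^2$. Modulo constants, these functions form a finitely generated Hilbert $\Gamma$--module. A finitely generated subgroup $H$ is \emph{rigid} if, on a Cayley graph of $H$, the coboundary of every Dirichlet function is an $\ell^2$--limit of coboundaries of finitely supported functions.
\end{defn}

\begin{lem}
\label{lem:Good}
There is a countable, dense, invariant set of Dirichlet functions $h$ with the following property. For every rigid $H$ and every $\epsilon>0$, the oscillation of $h$ is less than $\epsilon$ on all but finitely many cosets $xH$.
\end{lem}

\begin{proof}
A subspace of a finitely generated Hilbert module is \emph{essentially dense} if it contains closed submodules of arbitrarily small codimension. The image of a bounded equivariant map is essentially dense in its closure, and essential density is preserved by preimages and countable intersections \cite[Ch.~8]{Luck}. So for rigid $H$, the functions that differ by an element of $\ell^2\Gamma$ from a function constant on the cosets $xH$ are essentially dense. There are only countably many $H$.
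\end{proof}

We also use Tukia's classification \cite{Tuk}. In a torsion-free convergence group, a nontrivial subgroup preserving a set of one or two points is either infinite cyclic with two limit points or has a single limit point. Each of its nontrivial subgroups has the same limit set.

\section{Drilling along a surface subgroup}
\label{sec:Drill}

In this section $G$ is a finitely presented orientable $PD_3$ group without $\Z^2$ subgroups, and $F\le G$ is the group of a closed orientable surface of genus at least two. By coarse Jordan separation \cite[\S7]{KK}, $F$ separates $G$ into two deep components. Passing to a subgroup of index two if necessary, we assume that $F$ preserves each of them.

Let $\Pi$ be the universal cover of a one-vertex triangulation of the surface, with vertex set $F$. Let $d$ be a word metric on $G$ in which the edges of $\Pi$ have length one, and let $\nu(R)$ be the cardinality of an $R$--ball.

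\begin{defn}[Isolated]
Let $N$ be a finite index normal subgroup of $G$. A finite connected subgraph $\Theta$ of $\Pi/(F\cap N)$, with preimage $\tilde\Theta\subset\Pi$, is \emph{$R$--isolated} if every $n\in N$ with $d(\tilde\Theta,n\tilde\Theta)\le R$ lies in $F$.
\end{defn}

If $F$ were separable we could isolate the whole surface. The next lemma shows that residual finiteness alone isolates a useful part of it.

\begin{lem}
\label{lem:Isolated}
If $G$ is residually finite, then for every $R$ there exist $N$ and an $R$--isolated graph $\Theta$ such that $\pi_1\Theta$ has nonabelian image in $N$.
\end{lem}

\begin{proof}
For $h\ne1$, each nontrivial element of the centralizer $C(h)$ has a nontrivial power in common with $h$. Therefore $C(h)\cap F$ is cyclic.

Choose two edge labels of $\Pi$ that generate a free group. A positive word $w$ of length $m$ in these letters spells a $w$--invariant line $\ell$ through $1$, which is a quasigeodesic of $\Pi$ with uniform constants. Nearest point projection in the hyperbolic plane contracts exponentially. So there is $R_0$, independent of $w$, such that every essential loop of length at most $m\nu(R)$ in $\Pi/\langle w\rangle$ comes within $R_0$ of $\ell$. Put $R'=2R+R_0+1$.

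We claim that $w$ can be chosen so that no $h\in C(w)\setminus\langle w\rangle$ satisfies $d(\ell,h\ell)\le R'$. Suppose such an $h$ exists. Then $\sigma=u^{-1}hu'$ has length at most $R'$ for some $u,u'\in\ell$. Multiplying $h$ by a power of $w$, we may assume that $u$ and $u'$ are at most $m/2$ apart along $\ell$. The nontrivial element $u^{-1}hu=\sigma\,u'^{-1}u$ then belongs to a set of at most $\nu(R')2^{m/2+2}$ elements that does not depend on $w$. It commutes with the cyclic permutation $u^{-1}wu$ of $w$. A cyclic group contains at most one positive word of length $m$. So at most $m\nu(R')2^{m/2+2}$ of the $2^m$ words fail, and the claim follows for large $m$.

The elements $n$ with $d(\ell,n\ell)\le R'$ lie in finitely many double cosets $\langle w\rangle h\langle w\rangle$. Choose a finite index normal subgroup $N_1$ containing none of the corresponding nontrivial commutators $[h,w]$. Then
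\begin{equation}
\label{eq:Far}
 n\in N_1\ \text{ and }\ d(\ell,n\ell)\le R'\quad\Longrightarrow\quad n\in\langle w\rangle .
\end{equation}
Choose $f\in F\cap N_1$ not commuting with $w$.

For $n\in N_1$, let $O_n$ be the subgraph of $\Pi$ spanned by the vertices within distance $R$ of $n\ell$. By \eqref{eq:Far}, the subgraphs belonging to distinct cosets $n\langle w\rangle$ are disjoint and nonadjacent. Suppose $h\in(C(w)\cap N_1)\setminus F$. Then $O_h$ is $w$--invariant, has at most $m\nu(R)$ vertices modulo $w$, and stays farther than $R_0$ from $\ell$. Hence its components are finite, and so are those of $O_{fh}=fO_h$. A path in the plane $\Pi$ can be diverted around each of these components. So there is an edge path $a$ from $\ell$ to $f\ell$ missing all such $O_h$ and $O_{fh}$.

The elements $n$ with $d(a,n\ell)\le R$ lie in finitely many cosets $h\langle w\rangle$. Those with $d(a,nf\ell)\le R$ lie in finitely many cosets $h'\langle fwf^{-1}\rangle$. Choose $N\le N_1$ containing no nontrivial commutator $[h,w]$ or $[h',fwf^{-1}]$, and no $n\ne1$ with $d(a,na)\le R$. If $n\in N$ and $d(a,n\ell)\le R$, then $n$ commutes with $w$, so $n\in F$ by the choice of $a$. The same holds for $f\ell$. Together with \eqref{eq:Far}, this shows that the image $\Theta$ of $\ell\cup a\cup f\ell$ is $R$--isolated. Its fundamental group carries nontrivial powers of $w$ and $fwf^{-1}$, which do not commute.
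\end{proof}

Let $\Sigma$ be a regular neighborhood of such a graph in $\Pi/(F\cap N)$, and let $I=[-1,1]$. The handlebody $\Sigma\times I$ has boundary $S$ of genus at least two.

\begin{prop}[Drilling]
\label{prop:Drill}
There is $R$, depending only on $G$ and $F$, such that if $\Theta$ is $R$--isolated, then there is a pair $(Y,S)$, Poincar\'e over $\pi_1Y$, with
\[
\pi_1\bigl(Y\cup_S(\Sigma\times I)\bigr)=N.
\]
The induced map $\pi_1\Sigma\to N$ is the natural one.
\end{prop}

\begin{proof}
Let $X$ be a $50$--connected simplicial complex on which $G$ acts freely and cocompactly. Only degrees between $-1$ and $4$ matter in the end. Statements about acyclicity and homotopies are therefore asserted only in a range of degrees, which shrinks by a few at each step. The word \emph{bounded} means bounded in terms of $G$ and $F$ alone, with distances measured in universal covers. We triangulate as we go and use Alexander--Whitney cap products, which preserve subcomplexes.

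\emph{Step 1: a split model.} Color the vertices of $X$ with two colors, $F$--invariantly, according to the two sides of $F$, so that each color spans a connected subcomplex. The midlevels of the two-colored simplices form an $F$--cocompact wall $W$. It is connected because $X$ is simply connected. Cut $X$ along $W$, and attach to each half the mapping cylinder of an equivariant map $W\to\Pi$.

The union along $\Pi$ of the two resulting complexes is homotopy equivalent to $X\cup_W\Pi$. This space is simply connected, and its reduced chain complex is equivalent to the cone of $C_*(W)\to C_*(\Pi)$. So each half is simply connected, and its integral chain complex relative to $\Pi$ is dominated by a finite free $\Z F$--complex. Attaching finitely many $F$--orbits of cells makes the halves into highly connected complexes $X_\pm$ \cite{Wall65}. Put
\[
 X_1=X_-\cup(\Pi\times I)\cup X_+ .
\]
This complex agrees with $X$ outside a bounded neighborhood of $\Pi$. So there are bounded $F$--equivariant maps between $X$ and $X_1$ that are inverse up to bounded homotopy.

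\emph{Step 2: transplanting the model.} By isolation, the $R/2$--neighborhood of $\Theta$ in $X/(F\cap N)$ embeds in $X/N$. Begin a complex $X'$ with the cells of $X_1/(F\cap N)$ within $R/3$ of $\Theta$ and the remaining vertices of $X/N$. By induction on $k$, we define on $k$--cells a map $s\colon X/N\to X'$, a map $r\colon X'\to X/N$, and a homotopy from $sr$ to the identity.

On $k$--cells within distance $R/4-r_k$ of $\Theta$, use the data of Step~1. On any other cell, extend $r$ using the connectivity of $X$, and extend $s$ and the homotopy by attaching new cells to $X'$. The bounded constants $r_k$ are chosen to increase fast enough that the first rule, when it applies to a cell, applies to all the cells involved in its boundary. For large $R$, the new cells miss the $R/5$--neighborhood of $\Theta$.

Thus $X'$ is equivalent to $X/N$ through bounded maps and homotopies, and it contains $\Sigma\times I$. Let $Y$ be the complement of the interior of $\Sigma\times I$.

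\emph{Step 3: duality.} Push a fundamental cycle of $X/N$ into $X'$. Near $\Theta$ it restricts to a multiple of the orientation cycle of $\Pi\times I$. The multiple is nonzero, since the wall defines a nonzero class in $H^1_c(X/F)\cong H_2(F)$, so we may scale it to one. Deleting $\Sigma\times I$ leaves a relative cycle of $(Y,S)$ with boundary $[S]$. Let $\mathcal C$ be the mapping cone of its cap product on the universal cover of $Y$. We must contract $\mathcal C$ equivariantly.

The corresponding cone for $X$ has a $G$--equivariant contraction, which transfers to a bounded contraction for $X'$. Outside a bounded neighborhood of $\Sigma\times I$, this contraction involves only cells of $Y$ and loops that are nullhomotopic in $Y$. It therefore lifts to a bounded map $s_1$ of $\mathcal C$ with $\partial s_1+s_1\partial=1$ on all generators outside a bounded neighborhood of $\Sigma\times I$.

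Near $\Theta$, the complex $Y$ is the union of $A=X_-\sqcup X_+$ and the $3$--manifold $B=\overline{\Pi\setminus\Sigma}\times I$. Cap product maps the first of the following sequences to the second:
\begin{gather*}
0\to C^*(Y,S\cup B)\to C^*(Y,S)\to C^*(B,S\cap B)\to0,\\
0\to C_*(A)\to C_*(Y)\to C_*(B,A\cap B)\to0 .
\end{gather*}
So in this region $\mathcal C$ is an extension of the cone $\mathcal C_B$ for $B$ by the cone $\mathcal C_A$ for the pairs $(X_\pm,\Pi)$. Lefschetz duality gives a bounded contraction of $\mathcal C_B$ in every cover.

The same sequences for $X_1$, with $\Sigma$ empty, show that $\mathcal C_A$ is acyclic. Since $\R F$ has global dimension two, $\mathcal C_A$ has an $F$--equivariant contraction. It does not depend on $\Theta$, and it is bounded near $\Pi$ by cocompactness. It lifts to the universal cover of $Y$ because the $X_\pm$ are simply connected. Combining the two contractions gives a map $s_2$ with $\partial s_2+s_2\partial=1$ on all generators within $R/6$ of $\Theta$.

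For large $R$ we get $(1-\partial s_2-s_2\partial)(1-\partial s_1-s_1\partial)=0$. Hence $s_1+s_2(1-\partial s_1-s_1\partial)$ is a contraction.
\end{proof}

\begin{cor}
\label{cor:Pair}
Suppose also that $\pi_1\Theta$ has nonabelian image, and let $\Gamma$ be the largest torsion-free quotient of $\pi_1Y$. Then $(Y,S)$ is an irreducible Poincar\'e pair over $\Gamma$. The group $N$ is obtained from $\Gamma$ by killing the meridians of the handlebody, and $P$ has nonabelian image in $N$.
\end{cor}

\begin{proof}
The kernel of $\pi_1Y\to\Gamma$ is obtained by repeatedly killing torsion, so it has no real first homology. The map to the torsion-free group $N$ factors through $\Gamma$. It remains to prove irreducibility.

If it fails, then $\Gamma$ has a nontrivial almost invariant subset that is a union of cosets of $P$. The relative Stallings theorem \cite{Swa,DD} gives $\Gamma=\Gamma_1*\Gamma_2$ with $P\le\Gamma_1$ and $\Gamma_2\ne1$. Killing the meridians then writes the one-ended group $N$ as a nontrivial free product, which is impossible.
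\end{proof}

\section{Uniformizing the boundary}
\label{sec:Unif}

Throughout Sections \ref{sec:Unif}--\ref{sec:Vertex}, the group $\Gamma$ is torsion free, $(Y,S)$ is an irreducible Poincar\'e pair over $\Gamma$, and $P$ is infinite.

Fix a conformal structure on $S$. For a function $f$ on $\Gamma$, let $\tilde f$ be its piecewise linear extension to $\Omega$. Let $\E$ consist of the locally Lipschitz functions $u$ on $\Omega$ such that $du\in L^2$ and $u-\tilde f\in L^2$ for some Dirichlet function $f$. The space $\E$ is closed under composition with Lipschitz functions of several variables. Let $E$ be the closure of $d\E$ in the space of $L^2$ one-forms.

\begin{lem}
\label{lem:Lagrangian}
The space of $L^2$ one-forms on $\Omega$ is the orthogonal sum $E\oplus{*E}$.
\end{lem}

\begin{proof}
For Dirichlet functions $f$ and $f'$, assign to each triangle of $\tY$ the signed area of its image under $(f,f')$. This is a summable $2$--cocycle, so its sum over $\Gamma$ is a cocycle on $Y$. It vanishes on the boundary $[S]$, which says that $\int_\Omega d\tilde f\wedge d\tilde f'=0$. Since $E$ is the closed span of the forms $d\tilde f$ and $dC_c^\infty(\Omega)$, we get
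\begin{equation}
\label{eq:Isotropic}
 \int_\Omega\omega\wedge\omega'=0\qquad\text{for all }\omega,\omega'\in E .
\end{equation}
That is, $E\perp{*E}$.

Write $E=\overline{dC_c^\infty}\oplus L$ with $L$ harmonic. The $L^2$ harmonic forms on $\Omega$ have von Neumann dimension $2g-2$, so it suffices to show that $\dim L=g-1$. Use coefficients in the algebra of affiliated operators \cite[Ch.~8]{Luck}. Duality identifies the image of $H^1(Y)\to H^1(S)$ with the kernel of $H_1(S)\to H_1(Y)$. These two maps are adjoint, so each has rank $g-1$. As $H_1(\tY)=0$, every $\ell^2$ cocycle on $\tY$ is the coboundary of a Dirichlet function. So this rank equals $\dim L$.
\end{proof}

\begin{prop}
\label{prop:Kleinian}
There are a subgroup $\Gamma_0\ge P$, a discrete faithful representation $\Gamma_0\to PSL_2(\C)$, and an equivariant conformal embedding $z$ of $\Omega'=\Gamma_0\Omega_0$ onto a subset of $\hat\C$ of full measure.

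For bounded $u\in\E$, the function $u\circ z^{-1}$ lies in the Sobolev space $W^{1,2}(\hat\C)$, and such functions are dense modulo constants. In particular
\begin{equation}
\label{eq:Class}
 \int_{\Omega'}du\wedge dv=0\qquad\text{for all bounded }u,v\in\E .
\end{equation}
\end{prop}

\begin{proof}
Complexify $\E$ and $E$. By Lemma~\ref{lem:Lagrangian}, taking the $(0,1)$ part is an isomorphism from $E$ onto the $L^2$ forms of type $(0,1)$. Fix $p\in\Omega$ and a compactly supported function $\sigma$, smooth away from $p$, that is meromorphic near $p$ with a simple pole. There is a unique $\omega\in E$ for which $\theta_p=d\sigma+\omega$ has type $(1,0)$ away from $p$. This form is closed, hence meromorphic, and it is exact on each sheet. Up to a scalar it depends only on $p$. Let $\Omega_p$ be the union of the sheets on which $\theta_p\not\equiv0$.

Choose $u_n\in\E$ with $du_n\to\omega$, and put $z_n=\sigma+u_n$. We may arrange that, on a small disc $U$ about $p$, every $z_n$ equals a fixed injective primitive of $\theta_p$. Then $\|\bar\partial z_n\|_2\to0$.

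Every compactly supported smooth $2$--form $\beta$ on $\C$ can be written $da\wedge db$ with $a$ and $b$ Lipschitz. So $\int_\Omega u^*\beta=0$ for $u\in\E$, by \eqref{eq:Isotropic}. The function $z_n$ agrees outside $U$ with some $u\in\E$, and the two maps of $U$ together form a map of spheres of degree one. Therefore
\begin{equation}
\label{eq:Degree}
 \int_\Omega z_n^*\beta=\int_\C\beta .
\end{equation}

On each sheet of $\Omega_p$, there are constants $c_n$ such that $z_n-c_n$ converges locally in $W^{1,2}$ to a primitive of $\theta_p$. We claim that the $c_n$ are bounded. If not, apply \eqref{eq:Degree} to the translate by $c_n$ of a fixed nonnegative form whose pullback by this primitive is nonzero. Along a subsequence its support lies in $z_n(U)$, so the integral over $\Omega\setminus U$ vanishes. The negative part of that integral is $O(\|\bar\partial z_n\|_2^2)$, while the given sheet contributes a positive amount in the limit. This is a contradiction.

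After passing to a subsequence, $z_n$ converges almost everywhere on $\Omega_p$ to a meromorphic function $z$ with $dz=\theta_p$. In the limit, \eqref{eq:Degree} says that $z$ takes almost every value exactly once. Being open, $z$ is injective. For a smooth function $\phi$ on $\hat\C$ we have $\phi\circ z_n\in\E$. Hence
\begin{equation}
\label{eq:Smooth}
 d(\phi\circ z)\in E ,
\end{equation}
where the form is extended by zero outside $\Omega_p$.

Let $q\in\Omega_p\setminus\{p\}$. The function $1/(z-z(q))$ differs from some $\phi\circ z$ by a compactly supported function with a simple pole at $q$. By uniqueness, its differential is a multiple of $\theta_q$. Thus $\Omega_q=\Omega_p$, and these sets form a $\Gamma$--invariant partition of $\Omega$. Take $p\in\Omega_0$, and let $\Gamma_0$ be the stabilizer of $\Omega'=\Omega_p$.

For $\gamma\in\Gamma_0$, the function $z'=z\circ\gamma$ is also injective and satisfies \eqref{eq:Smooth}. So $d\bigl(1/(z'-z'(q))\bigr)$ is proportional to $d\bigl(1/(z-z(q))\bigr)$ for each $q$. Hence $z'=m\circ z$ on each sheet, for a M\"obius map $m$ that might depend on the sheet. Normalize $z'$ so that $m$ is the identity on $\Omega_0$. On any other sheet we then have $m'(\zeta)/(m(\zeta)-a)^2=1/(\zeta-a)^2$ for an open set of values $a$, so $m$ is the identity there too. This defines the representation. It is discrete and faithful because $\Gamma_0$ acts freely and properly on $z(\Omega')$.

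Finally, let $u\in\E$ be bounded, and let $\phi_1,\phi_2$ be smooth on $\hat\C$. Apply \eqref{eq:Isotropic} to $d(u\cdot\phi_1\circ z_n)$ and $d(\phi_2\circ z)$. In the limit,
\[
 \int_{\hat\C}(u\,d\phi_1+\phi_1\,du)\wedge d\phi_2=0 .
\]
So $du$ is the distributional derivative of $u$ on the sphere. Density follows from \eqref{eq:Smooth} by truncation, and \eqref{eq:Class} is Stokes' theorem on $\hat\C$.
\end{proof}

\begin{cor}
\label{cor:Abelian}
If every finitely generated subgroup of $H\le\Gamma_0$ is rigid, then $H$ is abelian.
\end{cor}

\begin{proof}
Otherwise $H$ contains a Schottky group $H'$ of rank two. Fix a small disc $\Delta\subset z(\Omega_0)$. For $u\in W^{1,2}(\hat\C)$ and $x\in H'$, let $\bar u(x)$ be the average of $u\circ x$ over $\Delta$. The domain of discontinuity of $H'$ is connected, so the Poincar\'e inequality shows that $u\mapsto\delta\bar u$ is a bounded map to $\ell^2$ cochains on $H'$.

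Since $H'$ is nonamenable, $\delta(\ell^2H')$ is closed. By rigidity it contains $\delta\bar u$ whenever $u$ comes from $\E$, and by density it does so for all $u$. But then every smooth function is constant on the limit set of $H'$, which is absurd.
\end{proof}

\section{A convergence action}
\label{sec:Conv}

Let $h$ be one of the functions of Lemma~\ref{lem:Good}, extended linearly to the $2$--skeleton of $\tY$. Let $e$ be an edge on which $h$ is not constant, and let $e^-$ be its lower end. For almost every $t\in h(e)$, the component of $h^{-1}(t)$ that meets $e$ is a two-sided graph. It separates, since $H_1(\tY)=0$. Define $h_e(x)$ to be the measure of the set of $t$ for which this component separates $x$ from $e^-$. These bounded functions have the following properties.
\begin{enumerate}
\item[(a)] On any connected subgraph, $\osc h_e\le\osc h$. In particular $h_e$ is Dirichlet.
\item[(b)] For almost every $s$, the edges on which $h_e$ crosses the level $s$ form a connected subgraph.
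\item[(c)] The cochain $\delta h$ is an $\ell^2$--convergent sum of coboundaries of Lipschitz functions of the $h_e$.
\end{enumerate}
To see (c), order the edges and assign each component of each level set to the first edge that it meets.

Enumerate all the functions $h_e$ as $f_1,f_2,\dots$, and write $W^j_s$ for the subgraphs in (b). Choose weights $\mu_j>0$ with $\sum\mu_j(\|f_j\|_\infty+\|\delta f_j\|_2)<\infty$, and a positive function $\kappa\in\ell^2\Gamma$. The \emph{size} of a nonconstant edge path is
\[
 \max\kappa+\sum\nolimits_j\mu_j\osc f_j ,
\]
where the maximum and the oscillations are taken along the path. The size $\rho(e)$ of a single edge is an $\ell^2$ function of $e$. Let the distance between distinct vertices be the infimum of the sizes of paths joining them, and let $\bar\Gamma=\Gamma\sqcup\Lambda$ be the completion. Balls and diameters now refer to this metric.

The group acts on $\bar\Gamma$ by uniformly continuous maps. Lipschitz functions on $\bar\Gamma$ are Dirichlet. Vertices are isolated, and any two vertices at distance less than $\epsilon$ are joined by a path within $\epsilon$ of each of them. We refer to the last property as \emph{local connectedness}.

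\begin{prop}
\label{prop:Convergence}
The space $\bar\Gamma$ is compact, and the following hold.
\begin{enumerate}
\item\label{item:Avoid} For each $\epsilon>0$ there is $\epsilon'>0$ such that, for all $\xi\in\Lambda$, every vertex outside $B(\xi,\epsilon)$ is joined to $1$ by a path missing $B(\xi,\epsilon')$.
\item\label{item:Conv} For each $\epsilon>0$ and all but finitely many $y\in\Gamma$, the map $y^{-1}$ sends the complement of $B(y,\epsilon)$ to a set of diameter less than $\epsilon$. Thus $\Gamma$ is a convergence group on $\bar\Gamma$.
\item\label{item:Rigid} A finitely generated subgroup with a single limit point is rigid. The set $\Lambda$ is infinite.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose there are vertices $x_n$ pairwise at distance at least $\epsilon$. We may assume that $f_j(x_n)\to a_j$ for each $j$. Choose $J$, a number $\theta>0$, and a finite set $K$ so that every path in
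\[
 U=\{\,x\notin K : |f_j(x)-a_j|<3\theta\text{ for all }j\le J\,\}
\]
has size less than $\epsilon$. For large $n$, the $x_n$ lie in distinct components $U_n$ of $U$. These components are not adjacent to $K$, and $\rho$ tends to zero on the edges that meet them.

Follow a path from $x_n$ toward the boundary of $U_n$ until some $|f_j-a_j|$ with $j\le J$ first exceeds $\theta$. After passing to a subsequence, there are a fixed $j$ and an interval of levels $s$ for which $W_s^j$ has an edge in every $U_n$ on which $|f_i-a_i|\le2\theta$ for all $i\le J$. Since $W^j_s$ is connected, it must leave $U_n$. In doing so it uses edges of total $\rho$--length at least $\theta\min_{i\le J}\mu_i$. Hence $\rho(W_s^j)=\infty$ for almost every such $s$. This contradicts
\[
 \int\rho(W^j_s)\,ds=\langle\rho,|\delta f_j|\rangle<\infty .
\]
So $\bar\Gamma$ is compact.

For (\ref{item:Avoid}), join each point of a finite $\epsilon/4$--net of vertices to $1$ by a fixed path, and use local connectedness.

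For (\ref{item:Conv}), suppose $y_n\to\eta$ and $y_n^{-1}\to\xi$, with $\eta,\xi\in\Lambda$. Translates of an $\ell^2$ function tend weakly to zero, so $\int\rho(y_n^{-1}W_s^j)\,ds\to0$. After passing to a subsequence, for all $j$ and almost all $s$ the connected graphs $y_n^{-1}W^j_s$ have $\rho$--length tending to zero. So they converge to $\xi$.

Each point of $\Lambda\setminus\{\eta\}$ has a neighborhood whose vertex set $U$ stays away from $\eta$ and is bounded by finitely many such graphs and finitely many further edges. Indeed, take a component of a set like the one displayed above, with generic levels. The boundary of $y_n^{-1}U$ converges to $\xi$, and $1\notin y_n^{-1}U$ for large $n$. By (\ref{item:Avoid}), the set $y_n^{-1}U$ converges to $\xi$. Compactness now gives (\ref{item:Conv}).

For (\ref{item:Rigid}), suppose $H$ has a single limit point. Each Lipschitz function of an $f_j$ tends to a constant along $H$. By truncation, its coboundary on $H$ is a limit of coboundaries of finitely supported functions. Property (c) and density show that $H$ is rigid. The group $\Gamma$ itself is neither rigid nor cyclic, since $\dim L=g-1>0$ in Lemma~\ref{lem:Lagrangian}. So $\Lambda$ has more than two points and is infinite.
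\end{proof}

The following lemma selects a point of a finite set that is ``farthest'' from a given small set.

\begin{lem}[Extreme points]
\label{lem:Extreme}
Let $J_n\subset\Gamma$ be finite sets containing $1$, and let $U_n\subset\Gamma$ be nonempty sets whose diameters tend to zero. After passing to a subsequence, there are $x_n\in J_n$ and $\xi\in\bar\Gamma$ such that $x_n^{-1}U_n\to\xi$, and the set of elements lying in $x_n^{-1}J_n$ for all large $n$ accumulates only at $\xi$.
\end{lem}

\begin{proof}
Fix distinct vertices $p$ and $q$, each at distance at least $\epsilon$ from all other points, and put $\epsilon_m=2^{-m}\epsilon$.

We first note an equicontinuity property. Given $r,r''>0$, there is $r'>0$ such that any $y\in\Gamma$ mapping a ball $B(u,r)$ to a set of diameter less than $\epsilon$ maps $B(u,r')$ to a set of diameter less than $r''$. Indeed, with finitely many exceptions $y^{-1}\notin B(u,r/2)$, since otherwise $y^{-1}p$ and $y^{-1}q$ would both lie in $B(u,r)$. So Proposition~\ref{prop:Convergence}(\ref{item:Conv}) applies.

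We now choose finite sets $K_m$ and radii $r_m$ inductively. A \emph{move of level $m$} from $u$ is a map $y^{-1}$ with $y\notin K_m\cup B(u,\epsilon_m)$. It leads to the point $y^{-1}u$, from which the next move starts. We require that every chain of moves of levels less than $m$ send $B(u,r_{m-1})$ into the $\epsilon_m/4$--ball about the image of $u$.

Begin with $r_0=\epsilon_1/4$. Given $r_{m-1}$, choose $K_m\supset\{p,q\}$ so large that every move of level $m$ sends $B(u,\epsilon_m/2)\cup\{p,q\}$ into the $r_{m-1}$--ball about the image of $u$. Then every chain of moves of levels at most $m$ sends $B(u,r_{m-1})$ into an $\epsilon_m/4$--ball, and equicontinuity provides $r_m$. If such a chain begins with a move of level $m$, it sends $p$ and $q$ into a common $\epsilon_m/4$--ball. So it is not the identity.

Choose $u\in U_n$ and $M=M(n)\to\infty$ with $U_n\subset B(u,r_M)$. Start with $x=1$. As long as some $y\in x^{-1}J_n$ gives a move of level at most $M$ from $x^{-1}u$, replace $x$ by $xy$. No $x$ occurs twice, as we see by starting a supposed cycle at a move of maximal level. So the process stops at some $x_n$. Then $x_n^{-1}U_n$ has diameter at most $\epsilon_M$, and
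\[
 x_n^{-1}J_n\subset K_m\cup B(x_n^{-1}u,\epsilon_m)\qquad\text{for all }m\le M .
\]
Pass to a subsequence along which $x_n^{-1}u$ converges.
\end{proof}

\section{Thin sets and parabolic subgroups}
\label{sec:Thin}

\begin{defn}[Thin]
A sheet function is \emph{thin at} $\xi\in\Lambda$ if the support of its coboundary accumulates at no point other than $\xi$. A subset $A\subset\Gamma$ is \emph{thin} if $1_A$ is. We write $\partial A$ for the support of $\delta1_A$.
\end{defn}

Level sets of thin functions are thin. By local connectedness, a function that is thin at $\xi$ is constant near every other point of $\Lambda$.

\begin{lem}
\label{lem:Nested}
Let $A$ and $A'$ be thin at distinct points $\xi$ and $\xi'$. If $A$ is empty near $\xi'$ and $A'$ is empty near $\xi$, then $A\cap A'=\varnothing$.
\end{lem}

\begin{proof}
The set $\partial(A\cap A')$ accumulates nowhere, so it is finite. Apply Lemma~\ref{lem:Duality}(\ref{item:Ends}).
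\end{proof}

After taking complements, the lemma shows that any two sets that are thin at distinct points are nested.

Call two vertices equivalent if no thin set separates them. The relation is $\Gamma$--invariant, so the class of $1$ is a subgroup $V\ge P$. Every thin function is constant on $V$.

\begin{prop}
\label{prop:Partition}
There is a $V$--invariant partition of $\Gamma\setminus V$ into thin sets $A_b$, in finitely many $V$--orbits, with the following properties.
\begin{enumerate}
\item\label{item:Parabolic} The stabilizer $H_b\le V$ of $A_b$ is noncyclic and has a single limit point $\xi_b$. The points $\xi_b$ are distinct, $A_b$ is thin at $\xi_b$, and $\partial A_b$ consists of finitely many $H_b$--orbits.
\item\label{item:Maximal} A nonempty set that is thin at $\xi$ and disjoint from $V$ lies in the unique $A_b$ that accumulates at $\xi$.
\item\label{item:Null} For each $\epsilon>0$, only finitely many $A_b$ have diameter greater than $\epsilon$.
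\end{enumerate}
\end{prop}

\begin{proof}
Suppose two thin sets are disjoint from $V$ and meet each other. Either they are thin at the same point or one contains the other, so their union is thin. Hence $\Gamma\setminus V$ is partitioned into \emph{directions}, each a maximal directed union of thin sets disjoint from $V$.

We show that the stabilizer in $V$ of a direction fixes a point. Let $\gamma\ne1$ preserve the direction. Let $A$ be a subset of the direction, thin at $\xi$, that contains some $x$ and $\gamma x$. If $\gamma\xi\ne\xi$, then $A$ and $\gamma A$ are nested. Replacing $\gamma$ by its inverse if necessary, we have $A\subset\gamma A$. Then $\gamma^{-n}x\in A$ and $\gamma^{-n}\notin A$ for all $n\ge0$. So $\xi$ is the limit of $\gamma^{-n}$ and is fixed by $\gamma$ after all. A single $A$ serves for any finite set of elements $\gamma$, and each of them has at most two fixed points. The assertion follows.

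Merge all directions whose stabilizers are nontrivial and have the same limit set, and call the resulting sets \emph{branches}. The stabilizer $H_b\le V$ of a branch $b$ is cyclic or has a single limit point. Stabilizers of distinct branches intersect trivially.

Call a triangle \emph{special} if it has a vertex in $V$ or has vertices in three distinct branches. There are only finitely many $V$--orbits of special triangles. To see this, suppose $\tau$ and $x\tau$ both have vertices in three distinct branches and $x\notin V$. Choose a thin set $A$ containing $x^{-1}V$ and disjoint from $V$. It lies in one branch, so it contains at most one vertex of $\tau$. Likewise the complement of $xA$ contains at most one vertex of $x\tau$. These two statements are incompatible, so $x\in V$.

For distinct branches $b$ and $b'$, let $\eta_{bb'}$ be the cochain equal to $1$ on the oriented edges from $b$ to $b'$ and zero on all edges not joining these branches. Define $\eta_{bV}$ similarly. The coboundary $\delta\eta_{bb'}$ is supported on the special triangles that meet both branches. There are only finitely many of these, since $H_b\cap H_{b'}=1$. Let $\beta_{bb'}$ be the finitely supported cochain given by Lemma~\ref{lem:Duality}(\ref{item:Cap}). By uniqueness it is equivariant and antisymmetric in $(b,b')$, and it is nonzero for only finitely many $V$--orbits of pairs. Put
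\[
 \zeta_b=\eta_{bV}+\sum\nolimits_{b'}\beta_{bb'} .
\]
This is a cocycle, because $\eta_{bV}+\sum_{b'}\eta_{bb'}=-\delta1_b$. It is $H_b$--invariant and is supported on finitely many $H_b$--orbits. The family $(\zeta_b)$ is locally finite, has finitely many $V$--orbits of nonzero members, and has sum $\delta1_V$.

Discard those $b$ with $\zeta_b=0$. For the others, $H_2(H_b)\ne0$ by Lemma~\ref{lem:Duality}(\ref{item:H2}). So $H_b$ is noncyclic and has a single limit point $\xi_b$, and these points are distinct. Write $\zeta_b=-\delta u_b$. The function $u_b$ is thin at $\xi_b$, so we may normalize it to vanish on $V$. Then $\sum u_b=1-1_V$.

Let $A_b=\{u_b\ne0\}$. These thin sets cover $\Gamma\setminus V$. Since $V$ accumulates at each $\xi_{b'}$, the set $A_b$ is empty near $\xi_{b'}$ for $b'\ne b$. By Lemma~\ref{lem:Nested} the $A_b$ are disjoint. This proves (\ref{item:Parabolic}).

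For (\ref{item:Maximal}), let $A$ be thin at $\xi$ and disjoint from $V$. It is empty near each $\xi_b\ne\xi$. By Lemma~\ref{lem:Nested}, it meets only those $A_b$ that accumulate at $\xi$. If $A_b$ accumulates at $\xi\ne\xi_b$, then it contains all vertices near $\xi$. So at most one $A_b$ accumulates at $\xi$.

For (\ref{item:Null}), divide $\partial A_b$ into classes under the equivalence relation generated by lying in a common triangle. Each class $W$ carries a nonzero relative cocycle, so it is infinite and accumulates at $\xi_b$. Its stabilizer in $H_b$ acts cocompactly on the connected graph $W$, so it is finitely generated. It is rigid by Proposition~\ref{prop:Convergence}(\ref{item:Rigid}). By Lemma~\ref{lem:Good} and property (a), the oscillation of each $f_j$ tends to zero on distinct translates of $W$. Hence their diameters tend to zero. There are finitely many $V$--orbits of classes, so the diameters of the sets $\partial A_b$ tend to zero. Now use Proposition~\ref{prop:Convergence}(\ref{item:Avoid}).
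\end{proof}

We next show that $V$ has no thin sets of its own.

\begin{lem}
\label{lem:NoThin}
There is a finite set $\Xi\subset V$ with the following property. Let $k\colon V\to\R$ be constant on cosets of $P$. Call $x\in V$ a \emph{jump} if $k(x)\ne k(xs)$ for some $s\in\Xi$. If the jumps accumulate at no point other than $\xi\in\Lambda$, then $k$ is constant.
\end{lem}

\begin{proof}
To each edge $e$ of $\bigcup\partial A_b$ assign a vertex $r(e)\in V$, equivariantly, taking $r(e)$ to be an endpoint of $e$ whenever possible. Let $\Xi$ contain the labels of the edges joining two vertices of $V$. Let it also contain the elements $r(e)^{-1}r(e')$ for which $e$ and $e'$ lie in a common triangle.

Suppose $\xi_b\ne\xi$, and let $\eta_b(e)=k(r(e))\,\delta1_{A_b}(e)$. Each triangle in the support of $\delta\eta_b$ gives a jump at bounded word distance from $\partial A_b$. Such jumps can accumulate only at $\xi_b$ and only at $\xi$, so there are finitely many of them. By Lemma~\ref{lem:Duality}(\ref{item:Cap}), we have $\eta_b=\delta k_b+\beta_b$ with $\beta_b$ finitely supported. Moreover $\beta_b=0$ if there are no such jumps.

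The function $k_b$ is thin at $\xi_b$. Normalize it to vanish on $V$. By Proposition~\ref{prop:Partition}(\ref{item:Maximal}) it is supported in $A_b$, so every edge in the support of $\beta_b$ meets $A_b$. If $\xi_b=\xi$, put $k_b=0$.

Extend $k$ to $\Gamma$ by setting it equal to $k_b$ on $A_b$. The cochains $\eta_b$ cancel across each edge of $\bigcup\partial A_b$, either against each other or against the value of $k$ on $V$. So $\delta k$ is supported on edges at jumps, on the supports of the $\beta_b$, and possibly on the one set $\partial A_b$ with $\xi_b=\xi$. By Proposition~\ref{prop:Partition}(\ref{item:Null}), any accumulation point of the supports of the $\beta_b$ is also an accumulation point of jumps. Thus the extension is thin at $\xi$, and it is constant on $V$.
\end{proof}

\section{The vertex group is Kleinian}
\label{sec:Vertex}

This section is devoted to the following theorem.

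\begin{thm}
\label{thm:Piece}
Let $(Y,S)$ be an irreducible Poincar\'e pair over a torsion-free group $\Gamma$, with $P$ infinite. There is a compact orientable $3$--manifold $M$ with hyperbolic interior, whose boundary consists of $S$ and tori $T_1,\dots,T_k$, such that the following holds.

The group $\Gamma$ is the fundamental group of a finite graph of groups with edge groups $\Z^2$ and with $\pi_1M$ as a vertex group. The edge groups incident to this vertex are $\pi_1T_1,\dots,\pi_1T_k$, and $\pi_1S\to\pi_1M\le\Gamma$ is the given map.
\end{thm}

The main step identifies the topological subgroup $V$ with a subgroup of the analytic one.

\begin{prop}
\label{prop:SingleClass}
We have $V\le\Gamma_0$.
\end{prop}

\begin{proof}
Let $\gamma\in V$. For each $s\in\Xi\cup\{\gamma\}$, fix an edge path $\alpha_s$ from $1$ to $s$. Let $D$ be as in Lemma~\ref{lem:Duality}(\ref{item:D}). It kills $2$--cycles, by irreducibility. So the formula $\lambda(\partial C)=DC(\alpha_\gamma)$ defines a linear function on $1$--cycles, which we think of as the linking number with $\alpha_\gamma$. Extend $\lambda$ to a $1$--cochain. Its coboundary has finite support.

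\emph{Step 1: small loops do not link.} We claim that $\lambda$ vanishes on all loops in sufficiently small balls centered on $\Lambda$. If not, there are loops $\ell_n=\partial C_n$ in arbitrarily small such balls for which $\beta_n=DC_n$ satisfies $\beta_n(\alpha_\gamma)\ne0$. The cochain $\delta\beta_n=D\ell_n$ is supported on the set $U_n$ of vertices within a fixed positive word distance of $\ell_n$. The diameters of the $U_n$ tend to zero. Put
\[
 J_n=\{\,x\in V:\beta_n(x\alpha_s)\ne0\text{ for some }s\in\Xi\cup\{\gamma\}\,\},
\]
and take $x_n$ and $\xi$ from Lemma~\ref{lem:Extreme}. Each $U_n$ has more than one point, so $\xi\in\Lambda$.

The coboundary of $\beta_n'=x_n^{-1}\beta_n$ leaves every finite set. Since $H_1(\tY)=0$, the cochain $\beta'_n$ vanishes on any given loop for large $n$. After passing to a subsequence, whether $\beta'_n$ vanishes on a path from $1$ to a given $x$ is eventually independent of $n$. Let $k(x)=1$ if it does, and $k(x)=0$ otherwise. Then $k$ is a sheet function. It is not constant on $V$, because $x_n\in J_n$. Each of its jumps lies in $x_n^{-1}J_n$ for all large $n$, so the jumps accumulate only at $\xi$. This contradicts Lemma~\ref{lem:NoThin}.

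\emph{Step 2: computing the flux.} Cover $\Lambda$ by finitely many balls $B(\xi_i,\epsilon)$ such that $\lambda=\delta p_i$ on $B(\xi_i,10\epsilon)$. By local connectedness, $p_i-p_j$ is a constant $c_{ij}$ on $B(\xi_i,2\epsilon)\cap B(\xi_j,2\epsilon)$. Choose Lipschitz functions $\phi_i$, supported in $B(\xi_i,\epsilon)$, whose sum is $1$ near $\Lambda$. Let $\hat\lambda$ be the Whitney form of $\lambda$ on $\Omega$. Outside a compact set,
\[
 \hat\lambda=\sum_i\tilde\phi_i\,d\tilde p_i
 =d\Bigl(\sum_i\tilde\phi_i\tilde p_i\Bigr)-\sum_{i,j}c_{ij}\,\tilde\phi_j\,d\tilde\phi_i .
\]
Stokes' theorem and \eqref{eq:Class} give
\[
 \int_{\Omega'}d\hat\lambda=-\sum_{i,j}c_{ij}\int_{\Omega'}d\tilde\phi_j\wedge d\tilde\phi_i=0 .
\]
On the other hand, this integral equals $D[\Omega'](\alpha_\gamma)=\pm\delta1_{\Gamma_0}(\alpha_\gamma)$. Hence $\gamma\in\Gamma_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Piece}]
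By Proposition~\ref{prop:SingleClass}, the group $V$ is Kleinian. The manifold $\bigl(\Hyp^3\cup z(V\Omega_0)\bigr)/V$ has boundary $S$. Each $H_b$ is abelian, by Proposition~\ref{prop:Convergence}(\ref{item:Rigid}) and Corollary~\ref{cor:Abelian}. Being noncyclic, it is a rank two parabolic group. Its centralizer in $V$ fixes $\xi_b$ and so equals $H_b$. Thus $H_b$ is a full cusp group. Remove open neighborhoods of these finitely many cusps to obtain $M$.

We have
\[
 \sum_{xP\subset V}\delta1_{xP}=-\sum_b\delta1_{A_b} .
\]
By Lemma~\ref{lem:Duality}(\ref{item:H2}), the class $[S]\in H_2(V)=H_2(M)$ is a combination of the boundary tori. Hence $H_3(M,\partial M)\ne0$, and $M$ is compact.

The $\Gamma$--translates of the sets $A_b$ and their complements are nested, by Proposition~\ref{prop:Partition}(\ref{item:Maximal}). Each edge of $\tY$ lies in the boundary of only finitely many of them. They are therefore the oriented edges of a $\Gamma$--tree \cite[Thm.~2.1]{Dun79}, which we subdivide if necessary. The vertex determined by $1\in\Gamma$ has stabilizer $V$. Its incident edges are the $A_b$, with stabilizers $H_b$.
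\end{proof}

\section{Filling the handlebody}
\label{sec:Fill}

We can now prove the main theorem.

\begin{thm}
\label{thm:Main}
Let $G$ be a finitely presented, residually finite $PD_3$ group with no subgroup isomorphic to $\Z^2$. If $G$ contains the fundamental group of a closed aspherical surface, then $G$ is the fundamental group of a closed hyperbolic $3$--manifold.
\end{thm}

\begin{proof}
After passing to subgroups of finite index, the standing assumptions of Section~\ref{sec:Drill} hold. Lemma~\ref{lem:Isolated}, Proposition~\ref{prop:Drill}, and Corollary~\ref{cor:Pair} give a finite index subgroup $N$ and an irreducible Poincar\'e pair $(Y,S)$ over a torsion-free group $\Gamma$. Let $M$ be as in Theorem~\ref{thm:Piece}, and let $\mathcal T$ be the Bass--Serre tree.

The kernel $K$ of $\Gamma\to N$ is generated by conjugates of the meridians, which are elliptic. So $\mathcal T/K$ is a tree on which $N$ acts. Its edge stabilizers are quotients of $\Z^2$ inside $N$, so they are cyclic. A $PD_3$ group does not split over a cyclic group, so $N$ fixes a vertex. This must be the vertex of $\pi_1M$, since $P$ has nonabelian image.

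It follows that $\pi_1M\to N$ is onto and that the quotient graph is a tree. Thus $\Gamma$ is the amalgam of $\pi_1M$ with finitely generated groups $B_j$ along the subgroups $\pi_1T_j$. The groups $B_j$ and $\pi_1T_j$ have the same cyclic image $C_j$ in $N$.

We claim that $H_1(T_j)\to H_1(B_j)$ has rank one. Let $B$ be the union of classifying spaces for the $B_j$, let $T=\bigcup T_j$, and let $Z=M\cup_TB$. Then $Z$ is a classifying space for $\Gamma$. Since $H_1(\tY)=H_2(\tY)=0$, the pair $(Z,S)$ inherits from $(Y,S)$ the duality isomorphisms for $k=1,2$. Its fundamental class restricts to that of $M$. Cap product maps the first of the following exact sequences to the second:
\begin{gather*}
H^1(Z,S)\to H^1(M,S)\to H^2(B,T)\to H^2(Z,S)\to H^2(M,S),\\
H_2(Z)\to H_2(M,T)\to H_1(B)\to H_1(Z)\to H_1(M,T).
\end{gather*}
By the five lemma, $H^2(B_j,T_j)\cong H_1(B_j)$. So the kernel of $H_1(T_j)\to H_1(B_j)$ has the same dimension as the image of $H^1(B_j)\to H^1(T_j)$. This proves the claim.

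Choose a homomorphism $\phi_j\colon B_j\to\Z$ that is nontrivial on $\pi_1T_j$. When $C_j\ne1$, take it to be the map onto $C_j$. In either case the kernel of $\phi_j$ on $\pi_1T_j$ is generated by a slope that dies in $N$. Fill each $T_j$ along this slope, and fill $S$ with the handlebody $\Sigma\times I$. We obtain a closed orientable $3$--manifold $M'$ and an epimorphism $\pi_1M'\to N$.

The group $\phi_j(\pi_1T_j)$ is the fundamental group of the $j$th filling solid torus. Let $K_j$ be the kernel of its map to $\pi_1M'$. Form the amalgam $Q$ of $\pi_1M'$ with the groups $\Z/K_j$ along the subgroups $\phi_j(\pi_1T_j)/K_j$. The maps $\phi_j$ and $\pi_1M\to\pi_1M'$ define a homomorphism $\Gamma\to Q$. It kills the meridians, so it factors through $N$. The composition $\pi_1M'\to N\to Q$ is the inclusion of a vertex group, and so it is injective. Therefore $\pi_1M'\cong N$.

The group $N$ is torsion free and one ended, and it contains no $\Z^2$. By geometrization \cite{MT}, the manifold $M'$ is hyperbolic. By Mostow rigidity, the action of $G$ by conjugation on the normal core of $N$ gives a proper cocompact isometric action of $G$ on $\Hyp^3$. This action is free because $G$ is torsion free.
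\end{proof}

\begin{cor}
\label{cor:Free}
Let $G$ be a finitely presented, residually finite $PD_3$ group without $\Z^2$ subgroups. Either $G$ is the fundamental group of a closed hyperbolic $3$--manifold, or every infinite index subgroup of type $FP_2$ is free.
\end{cor}

\begin{proof}
By Kapovich--Kleiner \cite{KK}, an infinite index subgroup of type $FP_2$ in a $PD_3$ group is free or contains a closed surface group. In the second case Theorem~\ref{thm:Main} applies.
\end{proof}

\end{document}
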